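\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{algorithm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ind}{\operatorname{ind}}

\title{Online Multi-Level Aggregation with a\\
$\mathrm{poly}(\log\log D)$ Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online Multi-Level Aggregation (MLA) on weighted trees of depth $D$, with deadlines or with general additive delay costs.
The best published dependence on the depth is linear in both models.
We give a deterministic algorithm with competitive ratio $O((\log\log D)^4\log\log\log D)$ for both.
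On trees with $n$ nodes we obtain the ratio $O((\log\log\log n)^5)$, improving on $O(\log n)$.
Instead of extending each service greedily, the algorithm reserves future service times and coordinates the reservations through a stable rounding rule.
The result for delays follows from an online reduction to deadlines that loses only a constant factor.
\end{abstract}

\section{Introduction}

In multi-level aggregation, requests appear over time at the nodes of a weighted rooted tree.
A service buys a subtree containing the root and clears the requests waiting in it.
Each request either has a deadline or pays for the time it waits.
The model contains TCP acknowledgment~\cite{dooly}, joint replenishment~\cite{bklms}, and message aggregation in networks~\cite{khanna}.

The central question about MLA is whether its competitive ratio must grow with the depth $D$ of the tree~\cite{bienkowski20,lin}.
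The known lower bounds are constants.
The upper bound has been linear in $D$ for deadlines since 2017~\cite{buchbinder}, and it became linear for delays only recently~\cite{ahmadian}.
Lu, Ren, Liu, and Tang~\cite{lu} showed that the shape of the tree is irrelevant when each batch pays only for its longest wait: the optimal ratios are then those of a single node.
Their argument uses an optimum that serves consecutive arrivals together.
No such optimum need exist when requests have individual deadlines or delay functions.

We show that the tree still has very little effect in these two standard models.
We do not obtain a constant ratio, and that question remains open.

\paragraph{Our results.}
All algorithms below are deterministic and work on arbitrary weighted trees.
\begin{enumerate}
\item For deadlines, we give an $O((\log\log D)^4\log\log\log D)$-competitive algorithm (Theorem~\ref{thm:deadline}).
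\item We reduce general delay costs to deadlines online, with a constant loss.
The same ratio therefore holds for delays (Theorem~\ref{thm:delay}), and the optimal ratios of the two models are within a constant factor of the deadline ratio (Corollary~\ref{cor:blackbox}).
\item On trees with $n$ nodes, both models admit the ratio $O((\log\log\log n)^5)$ (Corollary~\ref{cor:nodes}).
\end{enumerate}

\paragraph{Our techniques.}
In the algorithms of~\cite{buchbinder,azar19,ahmadian}, a served node spends a budget on the most urgent requests below it.
The nodes it buys do the same, and the cost is repeated at every level.
We keep the earliest-deadline budgets but use them only to decide which future demand to report to a \emph{planner}.
The planner reserves nested sets of service times and never cancels a reservation.

The difficulty is that a node can reserve a time only if all its ancestors do.
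As demand grows, a node needs times held by higher and higher ancestors.
There is a range of acceptable levels to copy from, but different choices by different nodes all burden the nodes in between.
We choose the level by a monotone rounding rule that uses $O(\log\log D)$ demand thresholds and rarely changes its output.
The rule borrows the binary search over prefix lengths from predecessor data structures~\cite{veb,willard}.

To apply the rule, we freeze one time interval per level, so that only $D$ choices exist.
A frozen structure is dissolved only when its top has become sparse, and this pays for the dissolution.
A hitting-set argument then shows that an average node sees few threshold crossings.

For delays, we charge each request to its ancestors from the root downward.
In this order, a new request can make a node more urgent only at times by which all its ancestors are already due.
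A request with a deadline behaves in the same way.

\paragraph{Related work.}
\emph{Dependence on the tree.}
Bienkowski et al.~\cite{bienkowski20} gave the first ratios depending only on $D$, which were exponential.
For deadlines, Buchbinder, Feldman, Naor, and Talmon~\cite{buchbinder} obtained $O(D)$; see also~\cite{mcmahan}.
For delays, Azar and Touitou obtained $O(D^2)$~\cite{azar19} and $O(\log n)$~\cite{azar20}.
Ahmadian, Chawla, Kumar, Purohit, and Zhang~\cite{ahmadian} proved the ratios $D$ for deadlines and $2D$ for delays.
Lin and Turoczy~\cite{lin} used heavy paths to obtain, for deadlines, a ratio linear in the caterpillar dimension.
The best deterministic lower bound is $4$, and it holds on paths~\cite{bienkowski21}.

\emph{Offline aggregation.}
The deadline problem has a $2$-approximation~\cite{becchetti,bienkowski21}.
Our benchmark is the node-by-node lower bound that underlies this guarantee.

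\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model and proves two facts about densities.
Section~\ref{sec:round} presents the rounding rule, and Section~\ref{sec:plan} uses it to build the planner.
Section~\ref{sec:deadline} treats deadlines.
Section~\ref{sec:ext} treats delays and the dependence on $n$, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}
\label{sec:prelim}

The tree $T$ is finite, rooted, and known in advance, and node $v$ has weight $w_v$.
Edge weights are the special case in which each weight sits at the lower endpoint.
Every root path has at most $D$ nodes.
The root has \emph{level} $D-1$, and a child's level is one less than its parent's.
A node counts as its own ancestor and descendant, and $T_v$ is the set of descendants of $v$.
A \emph{subtree} is a connected node set, its \emph{top} is its highest node, and it is \emph{rooted} if it contains the root.

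A request $r$ has a node $v(r)$ and an arrival time $a(r)$.
A service of a rooted subtree $S$ costs $w(S)$ and clears the pending requests in $S$.
In the \emph{deadline model}, $r$ must be cleared during $[a(r),d(r)]$.
In the \emph{delay model}, $r$ has a continuous nondecreasing function $f_r$ with $f_r(a(r))=0$.
It pays $f_r(t)$ if cleared at time $t$, and $\lim_{t\to\infty}f_r(t)$ if never cleared.
Deadlines and delay functions are revealed on arrival, and inputs are finite.
Competitive ratios have no additive term, and we do not optimize running time.
Iterated logarithms are taken to be at least $1$.

We assume that all weights are integers and at least $2$.
Indeed, a zero-weight node can be merged with its parent, and a zero-weight root separates the problem into independent ones.
Scaling all costs and rounding the weights up then loses a factor of at most $3/2$.

\paragraph{Phases.}
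For a deadline input $I$, each node $v$ divides time into \emph{phases}.
Let $g_v$ be the earliest deadline among the requests in $T_v$ that have arrived in the current phase, cleared or not, with $g_v=\infty$ if there are none.
The phase ends at time $g_v$, after the arrivals at that time.
Let $N_v$ be the number of phases that end.
The requests that end them have disjoint time windows, so
\[
\Phi(I):=\sum_v w_vN_v\le\OPT(I).
\]

\paragraph{Items, densities, and plans.}
An \emph{item} has a node and a \emph{position} in a linearly ordered set, and distinct items have distinct positions.
Let $m(S,X)$ count the items with node in $S$ and position in $X$.
The \emph{density} of $X$ at $v$ is
\[
\delta_v(X)=\max\{m(S,X)/w(S): S\text{ is a subtree with top }v\}.
\]
It is monotone and subadditive in $X$, and one new item raises it by at most $1/2$.

A \emph{plan} gives each node a set of \emph{cuts}, each placed immediately after an item, such that every cut of a node is also a cut of its parent.
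The cuts of $v$ divide the positions into intervals, called the \emph{gaps} of $v$.
A gap or cut of $v$ has weight $w_v$ and the level of $v$.
The density of a gap $G$ of $v$ is $\delta_v(G)$.
We use the following two facts repeatedly.

\begin{lemma}
\label{lem:density}
Suppose there are $M$ items, and let $\lambda>0$.
\begin{enumerate}
\item[(i)] Let $S$ be a subtree with top $a$, let $\delta_a(X)\le\mu<\lambda$, and let $A=\{v\in S:\delta_v(X)\ge\lambda\}$.
Then $(\lambda-\mu)\,w(A)\le\mu\,w(S\setminus A)$.
\item[(ii)] In every plan, the gaps of density at least $\lambda$ have total weight at most $M/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $O_v$ be the maximum of $m(S',X)-\lambda w(S')$ over subtrees $S'$ with top $v$.
Then $O_v=m(\{v\},X)-\lambda w_v+\sum_c\max\{O_c,0\}$, where $c$ ranges over the children of $v$.
Moreover, $O_v\ge0$ exactly when $\delta_v(X)\ge\lambda$.
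Let $U\supseteq A$ be the set of nodes reached from $A$ by descending through nodes with $O_v\ge0$.
On a component of $U$ with top $v$, the quantity $m-\lambda w$ equals $O_v\ge0$.
Since $S\cup U$ is a subtree with top $a$,
\[
\lambda w(U)\le m(S\cup U,X)\le\mu w(U)+\mu w(S\setminus A),
\]
which gives (i).

For (ii), give each gap of $v$ a bucket of capacity $\lambda w_v$.
Pour each item, as one unit of fluid, into the buckets of the gaps containing its position, starting at its node and overflowing toward the root.
Suppose that the bucket of a gap $G$ of $v$ does not fill, and let $S$ be a subtree with top $v$.
All items of $S$ in $G$ are then held at nodes of $S$.
They use one bucket per node, because $G$ lies in a single gap of each descendant of $v$.
Hence $m(S,G)<\lambda w(S)$.
So every gap of density at least $\lambda$ has a full bucket.
\end{proof}

\section{A Stable Rounding Rule}
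\label{sec:round}

This section maps a nonincreasing sequence to a place where it is neither maximal nor already past zero.
The map is monotone, and its output changes only a few times unless the sequence changes substantially.

\subsection{Rule Description}

Let $h\ge2$ be the least integer such that $H=2^h-1$ satisfies $2^H\ge D$.
Thus $h=O(\log\log D)$.
The \emph{cells} are $0,\dots,2^H-1$.
A \emph{profile} is a nonincreasing function $q$ from the cells to $\{0,\dots,2h\}$.

For $0\le\ell\le H$, the cells are divided into $2^\ell$ equal \emph{dyadic intervals} of \emph{depth} $\ell$.
Let $E$ be one of depth $\ell\ge1$.
Write $2^{\nu(E)}$ for the largest power of two dividing $\ell$, so that $0\le\nu(E)<h$.
Let $E^-$ be the dyadic interval of depth $\ell-2^{\nu(E)}$ containing $E$.
If $E^-$ has positive depth, then $\nu(E^-)>\nu(E)$.

The interval of depth $0$ is \emph{open}.
An interval $E$ of positive depth is
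\begin{align*}
\text{\emph{open}}\quad&\text{if $E^-$ is open and }q(\min E)\ge h+1+\nu(E),\\
\text{\emph{accepted}}\quad&\text{if it is open and }q(\max E)\ge h-\nu(E).
\end{align*}
Let $y(q)$ be the largest value of $\max E+1$ over accepted intervals, or $0$ if there are none.

\paragraph{Example.}
For $h=2$, the profiles $(4,3,2,2,2,1,0,0)$ and $(4,4,4,3,2,2,1,0)$ both accept $\{0,1,2,3\}$ and nothing to its right.
Both have $y=4$, although every threshold has moved.

\subsection{Analysis}

The next lemma lists all the properties that we need.

\begin{lemma}
\label{lem:round}
The rule has the following properties.
\begin{enumerate}
\item[(i)] If $q\le q'$ pointwise, then $y(q)\le y(q')$.
\item[(ii)] Cells $i<y(q)$ have $q(i)\ge1$, and cells $i\ge y(q)$ have $q(i)<2h$.
\item[(iii)] Let $q_1\le\dots\le q_L$ have outputs $y_1<\dots<y_L$.
Suppose that, for some integer $a$, all these profiles take only the values $a$ and $a+1$ on $J=\{y_1,\dots,y_L-1\}$.
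Then $L\le h+5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the first half of (ii) follow from the definition.
If $q(i)=2h$, then $\{i\}$ is accepted, which gives the second half.

For (iii), put $z=y_L-1$, and let $\lambda$ be the largest depth at which one dyadic interval contains $J$.
Fix $1<i<L$ and work with $q_i$.
Among the accepted intervals ending at $y_i-1$, let $E$ have the smallest depth $\ell$.
It meets $J$ and misses $z$, so $\ell>\lambda$.

We claim that $z\in E^-$.
Otherwise $E^-$ has positive depth and ends in $J$, so
\[
q_i(\max E^-)\ge q_i(\max E)-1\ge h-\nu(E)-1\ge h-\nu(E^-).
\]
Then $E^-$ is accepted, which contradicts the definition of $y_i$ or the choice of $E$.

Suppose first that $y_1\in E$.
Then $E^-\supseteq J$, so $\ell-2^{\nu(E)}\le\lambda<\ell$.
Hence $\nu(E)$ determines $\ell$, and $\ell$ determines $E$.
This case allows at most $h$ values of $y_i$.

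Suppose now that $y_1\notin E$, so that $E\subseteq J$.
Since $E$ is open, $a-h\ge\nu(E)$.
Put $u=2^{a-h}$.
Let $A$ be the first of $E^-,E^{--},\dots$ whose depth $\pi$ is a multiple of $2u$.
It contains $z$.
If $\pi>0$, then $q_i(\min A)\ge a+2$, so $A$ starts to the left of $J$.
In all cases $A\supseteq J$, and therefore $\pi\le\lambda<\ell<\pi+2u$.
Thus $\pi$ does not depend on $i$.

Write $[z]_d$ for the first cell of the depth-$d$ interval containing $z$.
Since $y_i\le z$ is the first cell of a depth-$\ell$ interval, $y_i\le[z]_d$ for all $d\ge\ell$.
We also claim that
\begin{equation}
\label{eq:round}
y_i\ge[z]_{d+u-1}
\end{equation}
whenever some $C\in\{E^-,E^{--},\dots\}$ has a depth $d$ divisible by $u$.
If not, the interval $E'$ of depth $d+u-1$ ending just before $[z]_{d+u-1}$ lies in $C$ and ends in $J$.
The intervals $E',E'^-,\dots$ that come before $C$ have $\nu<a-h$, and $q_i\ge a$ on all cells up to $z$.
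So they are all open, and $E'$ is accepted.
This contradicts the definition of $y_i$.

Apply~\eqref{eq:round} with $d=\pi$, and also with $d=\pi+u$ if $\ell>\pi+u$.
If $\ell<\pi+u$, we get $y_i=[z]_{\pi+u-1}$.
If $\ell=\pi+u$, we get $y_i\in\{[z]_{\pi+u-1},[z]_{\pi+u}\}$.
If $\ell>\pi+u$, we get $y_i=[z]_{\pi+2u-1}$.
This case allows at most three values, so $L-2\le h+3$.
\end{proof}

\section{Online Planning}
\label{sec:plan}

Items are now inserted one at a time, at arbitrary nodes and positions.
The planner starts with no cuts and may only add cuts.
Put $R=14h$.
After each insertion the plan must have the following property.
\begin{equation}
\label{eq:P}
\text{For every gap $G$ of a node $v$, some ancestor $a$ of $v$ has $\delta_a(G)<R$.}\tag{P}
\end{equation}
We show that cuts of total weight $O(h^3\log h)$ per item suffice.

\subsection{Algorithm Description}

Every gap is \emph{free}, \emph{linked}, or \emph{doomed}, and the initial gaps are free.
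We treat gaps as objects.
A split creates new gaps even when it has a single part, and making a gap free also creates a new gap.
Inclusions between gaps always refer to their intervals.

\paragraph{Splitting.}
The \emph{atoms} of a gap $G$ of $v$ are the gaps of the parent of $v$ inside $G$.
For the root, they are obtained by cutting $G$ after every item.
To \emph{split} $G$, make each atom with $\delta_v\ge1$ a part of its own.
Group the other atoms, from left to right, into maximal consecutive runs whose union has $\delta_v<1$, and make each run a part.
A part of density at least $2$ is linked, and its \emph{source} is the parent's gap with the same interval.
All other parts are doomed.
The root never has a linked gap.

A linked gap $G$ of $v$ is \emph{settled} if a current gap $G'\subseteq G$ of the parent has $\delta_v(G\setminus G')<1/2$.
This $G'$ is unique and is called the \emph{link} of $G$.
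At creation, the link is the source.

The planner is given in Algorithm~\ref{alg:plan}.
The quantities $\ind(G)$ and $y(G)$ in its last rule are defined below.

\begin{algorithm}[H]
\caption{The planner}
\label{alg:plan}
After each insertion, apply the first applicable rule, and repeat until none applies.
\begin{description}
\item[Settle.] Split a linked gap that is not settled.
\item[Release.] Take a doomed gap $G_0$.
Split, from top to bottom, all linked gaps from which $G_0$ is reached by following links.
Make $G_0$ and all the new parts free.
\item[Activate.] Split a free gap of density at least $5$.
\item[Advance.] Among the linked gaps with $\ind(G)<y(G)$, split one of highest level.
\end{description}
\end{algorithm}

\paragraph{Seeds and origins.}
The parts produced by Settle, Activate, or Advance are \emph{successors} of the split gap.
Write $G\preceq\tilde G$ if $\tilde G$ is reached from $G$ by zero or more successor steps.
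The \emph{seed} of $G$ is the unique free gap $F$ with $F\preceq G$.

Follow sources upward from $G$.
The gaps encountered, including $G$, have the same interval and are called the \emph{copies} of $G$.
If the last copy is free, it is the \emph{origin} $o(G)$, and its level is the \emph{index} $\ind(G)$.
The \emph{past} of $G$ is then the sequence of the seeds of its copies, from bottom to top.

\paragraph{Lines and profiles.}
Call a moment \emph{quiet} if none of the first three rules applies.
At a quiet moment, following links from a current gap $G$ ends at a free gap of density below $5$.
The \emph{line} of $G$ is the sequence of the seeds of the gaps encountered, starting with the seed of $G$.

The \emph{chain} of a past or a line consists of those members that are contained in all earlier members.
It always includes the last member.
For a free gap $F$ of an ancestor $u$ of $v$, put
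\[
\delta^*_v(F)=\min\{\delta_x(F):x\text{ lies on the path from }v\text{ to }u\}.
\]
This value is nonincreasing along a chain.

For a gap $G$ of $v$, define a profile $q_G$ as follows.
If $i$ is below the level of $v$, then $q_G(i)=2h$.
Otherwise let $F$ be the first member of level at least $i$ in the chain of the line of $G$, and set
\[
q_G(i)=\min\{2h,\lfloor\delta^*_v(F)/7\rfloor\},
\]
with $q_G(i)=0$ if there is no such member.
Finally, $y(G)=y(q_G)$.

\subsection{Analysis}

The analysis has three steps.
We first prove that the planner is well defined and maintains~\eqref{eq:P}.
We then bound the work of the first three rules by a potential.
Finally, we bound the work of Advance.

The first lemma says that pasts and lines are only ever extended.

\begin{lemma}
\label{lem:consistent}
Let $G\preceq\tilde G$.
\begin{enumerate}
\item[(i)] If $\tilde G$ has an origin, then so does $G$.
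At each level up to $\ind(G)$, the copy of $G$ precedes the copy of $\tilde G$ in the order $\preceq$.
Thus the past of $G$ is a prefix of the past of $\tilde G$.
\item[(ii)] If $G$ is current at a quiet moment, then it has an origin, and its past is a prefix of its line.
If $\tilde G$ is current at a later quiet moment, then its line extends that line of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let a linked gap $A$ of $v$ be settled with link $A'$.
At most one item is inserted before $A$ is next settled or split, so $\delta_v(A\setminus A')<1$ at that moment.
Hence the next link of $A$, or the source of any linked successor of $A$, lies inside $A'$.
It is obtained from $A'$ by successor steps.
Indeed, Release runs only when $A$ is settled, and a release that includes $A'$ also includes $A$.

So along any successor path, the sources and links, listed in time order, are nondecreasing in $\preceq$.
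Applying this statement level by level compares the copies of $G$ with those of $\tilde G$.
It likewise compares the copies of $G$ with its iterated links, and these with the later iterated links of $\tilde G$.
Comparable gaps have the same seed, a free gap has no predecessor, and a doomed gap has no successor.
Both parts follow.
\end{proof}

\begin{lemma}
\label{lem:correct}
When Advance splits $G$, any linked successor has index at least $y(G)$.
The planner stops after each insertion, and then~\eqref{eq:P} holds.
\end{lemma}

\begin{proof}
A linked successor has the link $G'$ of $G$ as its source, so its index is $\ind(G')$.
If $G'$ is free, then $q_G$ vanishes at its level, and Lemma~\ref{lem:round}(ii) gives $y(G)\le\ind(G')$.
Otherwise, the chain for $G$ without its first member is a subsequence of the chain for $G'$, so $q_G\le q_{G'}$.
Since $G$ was chosen highest, $y(G)\le y(G')\le\ind(G')$.

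Only finitely many splits can add a cut.
Settle always adds one, and doomed gaps arise only from such splits.
Thus Settle, Release, and Activate run finitely often.
An Advance that adds no cut raises an index, so the planner stops.

At that point, free gaps have density below $5$.
A linked gap $G$ of $v$ has $\ind(G)\ge y(G)$, so $q_G(\ind(G))<2h$ by Lemma~\ref{lem:round}(ii).
Its origin belongs to the chain and has the same interval as $G$.
Hence $\delta_v^*(o(G))<R$, which gives~\eqref{eq:P}.
\end{proof}

Fix a run with $M$ items.
Let $\psi_c(v)$ be the sum of $\min\{\delta_v(G),c\}$ over the current gaps $G$ of $v$.
Neither insertions nor splits decrease it.
Let $V'$ be the set of nodes at which Activate is ever applied; other nodes never split a gap.
Using the final values, put
\[
\Psi=\sum_{v\in V'}w_v\psi_5(v).
\]
This potential pays for the first three rules.

\begin{lemma}
\label{lem:three}
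The gaps split by Settle, Release, and Activate have total weight $O(\Psi)$.
\end{lemma}

\begin{proof}
Consider a split by Settle.
If some part has density at least $1$, it is an atom, and the rest of the gap has density at least $1/2$.
If no part does, the densities of the parts sum to at least $2$.
Either way $\psi_1$ grows by at least $1/2$, so these splits have weight at most $2\Psi$.

Call a free gap of a node in $V'$ \emph{thin} if its density at creation is below $4$, and \emph{thick} otherwise.
The initial gaps are thin.
A thin gap raises $\psi_5$ by at least $1$ before it is activated, so the activated thin gaps have weight at most $\Psi$.
The other thin gaps are final.
Let $\Lambda$ be the sum of $w_v\min\{\delta_v(G),1\}$ over all thin gaps, evaluated at creation.
Then $\Lambda\le2\Psi$.

Now consider one release.
A new part of density at least $1$ is an atom inside the former link.
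So it has the same interval as $G_0$ or as a new part at the parent.
The new free gaps therefore fall into groups, each consisting of one interval on a subtree.
In a group, the top has some density $\mu<2$ and all other members have density at least $1$.
By Lemma~\ref{lem:density}(i) with $\lambda=4$, the thick members weigh at most $\mu/2\le\min\{\mu,1\}$ times the thin members.
This is at most the group's contribution to $\Lambda$.

Hence all thick gaps weigh at most $\Lambda$, and the activated gaps weigh at most $\Psi+\Lambda$.
For a gap split by Release, the values $\min\{\delta_v,1\}$ of its parts sum to at least $1$.
These gaps thus weigh at most $2\Lambda$.
\end{proof}

To analyze Advance, we group the linked gaps and the activated free gaps into \emph{blocks}.
Each of these gaps has final density at least $2$.
Process them in order of creation.
A free gap starts a block.
A linked gap $G$ of $v$ joins the block of its predecessor if the first gap $G_1$ of that block has final density $\delta_v(G_1\setminus G)<1$.
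Otherwise $G$ starts a block.
Two successors of one gap cannot both join, so every block is a successor path.
Let $W$ be the total weight of the blocks, a block of $v$ having weight $w_v$.

\begin{lemma}
\label{lem:blocks}
$W=O(\Psi)$.
\end{lemma}

\begin{proof}
Fix $v$ and use final densities.
Arrange its blocks in a forest according to the descent of their first gaps through all operations, including releases.
Any family of disjoint unions of final gaps, each of density at least $1$, has at most $\psi_1(v)$ members.
So the forest has at most $\psi_1(v)$ leaves, and at most that many blocks with two or more children.

Consider a block with exactly one child, and let $G_1$ and $G_2$ be their first gaps.
Either $G_2$ is an activated free gap, or $\delta_v(G_1\setminus G_2)\ge1$.
The sets $G_1\setminus G_2$ of different such blocks are disjoint.
Hence $v$ has at most $3\psi_1(v)$ blocks plus one per activation, and Lemma~\ref{lem:three} applies.
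\end{proof}

In the rest of this section, \emph{time} $t\in\{0,\dots,M\}$ means that densities count the first $t$ items.
Let $k\ge1$ be an integer.
A \emph{$k$-window} of $v$ is a pair $G\preceq\tilde G$ of gaps of $v$ with origins, such that at some time $t$,
\begin{equation}
\label{eq:window}
\delta_v^*(o(G))\ge k+2\qquad\text{and}\qquad\delta_v^*(o(\tilde G))<k.
\end{equation}
Its \emph{span} is the segment from $o(G)$ to $o(\tilde G)$ in the chain of the past of $\tilde G$.
The next lemma is the heart of the analysis.
It implies that an average block has only $O(k)$ windows with disjoint spans.

\begin{lemma}
\label{lem:windows}
For each $k$, there are sets $Z_v$ of free gaps such that $Z_v$ meets the span of every $k$-window of $v$, and $\sum_vw_v|Z_v|\le4(k+1)W$.
\end{lemma}

\begin{proof}
Let $F$ be a free gap of an ancestor of $x$.
Let $s(x,F)$ be the last time at which $\delta_x^*(F)<k$.
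Say that $x$ \emph{stops} $F$ if $\delta_x(F)<k$ at this time, and that $F$ is \emph{dense} for $x$ if $\delta_x(F)\ge k+1$ at this time.
The node of $F$ stops $F$.
If $x$ does not stop $F$, then its parent $p$ has $s(p,F)=s(x,F)$.

A window $(G,\tilde G)$ of $v$ \emph{visits} the nodes from $v$ up to and including the first one that stops $o(G)$ or $o(\tilde G)$.
At a visited node $x$, both gaps have copies, and these lie on one successor path by Lemma~\ref{lem:consistent}(i).
The copies are distinct, so both belong to blocks.
With $t$ as in~\eqref{eq:window},
\begin{equation}
\label{eq:visit}
\delta_x(G)\ge k+2\text{ at time }t,\qquad s(x,o(\tilde G))=s(v,o(\tilde G))\ge t.
\end{equation}

We construct the sets from the root downward, so that $Z_x$ meets the span of every window visiting $x$.
The \emph{candidates} for $x$ are the members of its parent's set and the free gaps that $x$ stops.
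By induction, the span of every window visiting $x$ contains a candidate.
Put all dense candidates into $Z_x$.
We show that four more candidates per block of $x$ suffice.

Fix a block $\beta$ of $x$, and consider the visiting windows for which the copy of $\tilde G$ lies in $\beta$.
By Lemma~\ref{lem:consistent}(i), their spans are segments of one chain, namely that of the past of the latest such copy.
All spans containing a given member of this chain can be met by two candidates: take the nearest one on each side, allowing the member itself.

If the copy of $G$ lies outside $\beta$, the span contains the origin of the first gap of $\beta$.
Two candidates handle these windows.
Among the remaining windows, choose $(G_*,\tilde G_*)$, with time $t_*$, so that $\ind(\tilde G_*)$ is smallest.
Two more candidates handle those whose spans contain $o(\tilde G_*)$.

Any member $F$ of any other remaining span comes after $o(\tilde G_*)$ in the chain and contains the last gap of $\beta$.
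The first fact and~\eqref{eq:visit} give $s(x,F)\ge t_*$.
The second fact and the definition of blocks give $\delta_x(G_*\setminus F)<1$.
By~\eqref{eq:visit}, $\delta_x(F)\ge k+1$ from time $t_*$ on.
So every candidate in such a span is dense and already belongs to $Z_x$.

It remains to count.
Fix a free gap $F$ and consider the nodes $x$ with $F\in Z_x$.
If such a node does not stop $F$, then its parent is also such a node and has the same value of $s$.
These nodes therefore split into subtrees, each with a common time $s$ at which its top has density below $k$ on $F$.
By Lemma~\ref{lem:density}(i), the nodes for which $F$ is dense weigh at most $k$ times the others.
Summed over $F$, the others weigh at most $4W$.
\end{proof}

We now combine this lemma with the stability of the rounding rule.

\begin{lemma}
\label{lem:advance}
The gaps that Advance splits into at least two parts have total weight $O(h^3W)$.
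\end{lemma}

\begin{proof}
Let $A_1\supsetneq\dots\supsetneq A_p$ be these gaps in one block of a node $v$.
Blocks with $p\le1$ contribute at most $W$, so assume $p\ge2$.
Let $q_i$ and $y_i$ be the profile and output of $A_i$ when it is split.
Lemmas~\ref{lem:consistent} and~\ref{lem:correct} give
\[
\ind(A_i)<y_i\le\ind(A_{i+1})\qquad(i<p).
\]
Each $q_i$ can be computed from the line of $A_p$, using the densities at the split of $A_i$.
Indeed, that line extends the line of $A_i$, and the value is $0$ from the last member of the shorter line on.
In particular, $q_1\le\dots\le q_p$.

Put $m=\lfloor(p-2)/(h+6)\rfloor$ and $B_j=A_{2+j(h+6)}$ for $0\le j\le m$.
Let $t_j$ be the time at which $B_j$ is split.
Let $e(j,j')$ be the value of $\min\{R,\delta^*_v(o(B_j))\}$ at time $t_{j'}$.

Fix $j<m$.
The $h+6$ splits starting with that of $B_j$ have strictly increasing outputs between $\ind(B_j)$ and $\ind(B_{j+1})$.
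On these cells, their profiles lie between $\lfloor e(j+1,j)/7\rfloor$ and $\lfloor e(j,j+1)/7\rfloor$.
Lemma~\ref{lem:round}(iii) therefore forces $e(j,j+1)-e(j+1,j)>7$.
Let $\Delta_j$ be the larger of $e(j,j)-e(j+1,j)$ and $e(j,j+1)-e(j+1,j+1)$.
Adding these two differences gives
\[
2\Delta_j>7+e(j,j)-e(j+1,j+1).
\]
The pair $(B_j,B_{j+1})$ is a $k$-window for at least $\Delta_j-3$ integers $k\in[1,R]$.
Summing over $j$, the block yields at least $(m-R)/2$ windows, counted over all $k$.

We claim that a free gap $F$ lies in the spans of at most two pairs $(B_j,B_{j+1})$ of $v$.
If it lies in one, then $A_1\supsetneq F\supseteq A_p$.
Every gap of the block up to $A_p$ has its origin in the same chain as $F$, so it is comparable with $F$ by inclusion.
Thus some gap of the block strictly contains $F$ and has a successor inside $F$.
This is the last gap of $v$ that ever strictly contains $F$, so $F$ determines the block.
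Within the block, the indices of the $B_j$ strictly increase, so the level of $F$ leaves at most two choices of $j$.

By Lemma~\ref{lem:windows}, summing over all blocks,
\[
\sum w_v\,\frac{m-R}{2}\le\sum_{k=1}^R2\cdot4(k+1)W.
\]
Hence $\sum w_vm=O(h^2W)$, and $p\le(m+1)(h+6)+1$ completes the proof.
\end{proof}

We can now state the guarantee of the planner.

\begin{theorem}
\label{thm:plan}
The planner maintains~\eqref{eq:P}.
After $M$ insertions, its cuts have total weight $O(h^3\log h)\cdot M$.
\end{theorem}

\begin{proof}
Property~\eqref{eq:P} is Lemma~\ref{lem:correct}.
In any split, the values $\min\{\delta_v,1\}$ of two consecutive parts sum to at least $1$.
So a split that raises $\psi_1(v)$ by $\gamma$ adds at most $2+2\gamma$ cuts.
By Lemmas~\ref{lem:three}, \ref{lem:blocks}, and~\ref{lem:advance}, the cuts have weight $O(h^3\Psi)$.
Since $w(V')\le\Psi$, the final gaps of the nodes in $V'$ have weight $\Gamma=O(h^3\Psi)$.
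Lemma~\ref{lem:density}(ii) gives
\[
\Psi\le\int_0^5\min\{\Gamma,M/\lambda\}\,d\lambda\le M\bigl(1+\ln(1+5\Gamma/M)\bigr).
\]
Thus $\Psi/M\le1+\ln(1+O(h^3)\Psi/M)$, which implies $\Psi=O(M\log h)$.
\end{proof}

\section{Online Algorithm for MLA with Deadlines}
\label{sec:deadline}

We now feed the planner with items that describe upcoming phase ends.
New requests can move a phase end earlier many times, so we cannot report every value of $g_v$.
A report is made only when an ancestor can pay for it if it becomes obsolete.

\subsection{Algorithm Description}

Put $K=4R$.
Every nonroot node $v$ with $g_v<\infty$ \emph{owns} $Kw_v$ \emph{tokens}, each with \emph{stamp} $g_v$.
They are replaced by new tokens when $g_v$ decreases, and they \emph{expire} when the phase ends.
Tokens are ordered by stamp, then by decreasing level of the owner, and then by a fixed rule.

Every node $a$ has a \emph{bag} with room for $Kw_a$ tokens, and a token lies in at most one bag.
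A token is \emph{available} to $a$ if its owner is in $T_a\setminus\{a\}$, its stamp is less than $g_a$, and it is not in the bag of any node of $T_a$.

Positions for the planner are pairs (stamp, serial number), ordered lexicographically.
A cut has the stamp of the item just before it.
We write $(t,d]$ for the set of positions with stamps in that interval.
Let $G_v(t)$ be the gap of $v$ containing the position $(t,\infty)$, which follows all items of stamp at most $t$.
If $v$ has no cut with stamp in $(t,d]$, then $(t,d]\subseteq G_v(t)$.

A cut is \emph{due} if its stamp is at most the current time.
A node is \emph{flagged} if, since its last service or the start of the input, one of its phases has ended or its set of due cuts has grown.
A node $v$ is \emph{heavy} at time $t$ if $\delta_v(G_v(t))\ge K$.
Algorithm~\ref{alg:deadline} uses these notions.

\begin{algorithm}[H]
\caption{MLA with deadlines}
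\label{alg:deadline}
At every time $t$ at which a request arrives, a phase ends, or the root has a cut with stamp $t$:
\begin{enumerate}
\item Process the arrivals and update the values $g_v$.
From the bag of each node $a$, \emph{discard} the tokens with stamp at least $g_a$.
Discarded tokens that were not replaced remain with their owners.
\item End the phases with $g_v=t$.
\item While some node has room in its bag and an available token, move the first such token into that bag.
If the token was in no bag, give the planner two items with its stamp, one at its owner and one at the owner's parent.
\item If the root's phase has just ended or the root has a cut with stamp $t$, serve the maximal rooted subtree whose nodes are all flagged or heavy.
\end{enumerate}
\end{algorithm}

The root is flagged whenever Step~4 makes a service.

\subsection{Analysis}

We first bound the number of items and show that unreported demand is preceded by dense reported demand.
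We then prove feasibility and bound the cost.

\begin{lemma}
\label{lem:tokens}
Every token that a node has taken in its current phase precedes every token now available to it.
The planner receives at most $4K\Phi(I)$ items.
\end{lemma}

\begin{proof}
We claim that no token becomes available to $a$ in the course of a phase of $a$.
Tokens move between bags only downward.
So a token could become available only by being created in $T_a$, or by being discarded from a bag in $T_a$.
Either event is caused by a request in $T_a$ whose deadline is at most the token's stamp.
Then $g_a$ is at most the stamp as well.
This proves the claim, and with it the first assertion.

Suppose that $a$ discards a token with stamp $s$, so that $g_a\le s$.
Any token taken later in this phase would have stamp at least $s$ and less than $g_a$, which is impossible.
So $a$ discards at most $Kw_a$ tokens per phase, and a phase with a discard eventually ends.
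A replaced token that lies in a bag is discarded at the moment of replacement.
Hence each entry from outside the bags is followed by a discard or an expiry.
There are at most $K\Phi(I)$ of each, and each entry creates two items.
\end{proof}

\begin{lemma}
\label{lem:saturated}
If a token with stamp at most $d$ is available to $x$ after Step~3 at time $t$, then $\delta_x((t,d])\ge K$.
\end{lemma}

\begin{proof}
Call a node \emph{full} if its bag is full and holds only stamps at most $d$.
Call a node $z$ \emph{covered} if $g_z\le d$ and all tokens it owns lie in bags.
By Lemma~\ref{lem:tokens}, a node with an available token of stamp at most $d$ is full.
In particular, $x$ is full.

Let $u$ be full, let $\theta$ be a token in its bag, and let $z$ lie strictly between $u$ and the owner of $\theta$.
If $g_z$ exceeds the stamp of $\theta$, then $\theta$ is available to $z$, and $z$ is full.
Otherwise the tokens owned by $z$ precede $\theta$, so none is available to $u$.
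Their stamps are less than $g_u$, so they lie in bags, and $z$ is covered.

Let $S$ be the smallest set that contains $x$ and, for each full $u\in S$ and each token in its bag, contains the path from $u$ to the parent of the token's owner.
Then $S$ is a subtree with top $x$, and each of its nodes is full or covered.
A full node $u\in S$ accounts for $Kw_u$ items in $S$ placed at parents of owners.
A covered node $z\in S$ accounts for $Kw_z$ items placed at $z$ as the owner.
These items are distinct, and their stamps lie in $(t,d]$.
\end{proof}

\begin{lemma}
\label{lem:feasible}
Every request is cleared by its deadline.
\end{lemma}

\begin{proof}
Fix a request at $v$ with window $[a,d]$.
Call a pair $(x,t)$ \emph{final} if $x$ is an ancestor of $v$ that is served at time $t\in[a,d]$, and at that moment
\[
g_x>d,\qquad x\text{ has no cut with stamp in }(t,d],\qquad\delta_x((t,d])<K.
\]
A phase of the root ends in $[a,d]$, so the root has a last service in $[a,d]$.
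That service gives a final pair.
The first two conditions hold because it is the last, and the third follows from~\eqref{eq:P}.

Let $(x,t)$ be a final pair with $x$ as low as possible, and suppose that $v$ is not served at time $t$.
Let $z$ be the highest ancestor of $v$ that is not served then.
It lies strictly below $x$ and is neither flagged nor heavy.
It has no cut with stamp in $(t,d]$, because $x$ has none.

By Lemma~\ref{lem:saturated}, no token with stamp at most $d$ is available to $x$.
If $g_z\le d$, all tokens of $z$ would therefore lie in bags, and their items would make $z$ heavy.
So $g_z>d$, which means that a phase of $z$ has ended since the request arrived.
As $z$ is not flagged, its last service was at some time $t_0\in[a,t)$, and no phase of $z$ has ended since.
Thus $g_z>d$ at time $t_0$.

At time $t$, the node $z$ has no cut with stamp in $(t_0,t]$, since such a cut would flag it.
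Hence it has none in $(t_0,d]$, and $(t_0,d]\subseteq G_z(t)$.
Since $z$ is not heavy, $\delta_z((t_0,d])<K$.
Cuts and items are never removed, so both statements also held at time $t_0$.
Then $(z,t_0)$ is final, contradicting the choice of $x$.
\end{proof}

Heavy nodes are served without a reservation.
The next lemma shows that they at most double the cost.

\begin{lemma}
\label{lem:heavy}
At any service time $t$, heavy nodes carry at most half the weight of any rooted subtree.
\end{lemma}

\begin{proof}
Keep only those items whose position lies in $G_u(t)$, where $u$ is the item's node.
A heavy node $v$ still has density at least $K$ on the set of all positions, because $G_v(t)\subseteq G_u(t)$ for $u\in T_v$.
We claim that the root has density at most $2R$.

Give each node $a$ a bucket of capacity $Rw_a$.
Pour in the kept items to the right of $(t,\infty)$, from left to right, each starting at its node and overflowing toward the root.
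Suppose that an item at $u$ overflows the root.
For an ancestor $a$ of $u$, let $S_a$ be the maximal subtree with top $a$ whose buckets are all full.
Its buckets contain only fluid from items in $S_a$.
All items poured so far have positions in $G_u(t)$.
So $\delta_a(G_u(t))\ge R$ for every ancestor $a$ of $u$, contradicting~\eqref{eq:P}.

Hence nothing overflows the root, and a rooted subtree $S$ contains at most $Rw(S)$ of these items.
The same argument applies on the left, which proves the claim.
Now apply Lemma~\ref{lem:density}(i) to the kept items with $\mu=2R$ and $\lambda=K=4R$.
\end{proof}

We are ready for the main result.

\begin{theorem}
\label{thm:deadline}
Algorithm~\ref{alg:deadline} is feasible and costs $O(h^4\log h)\cdot\Phi(I)$.
Its competitive ratio is therefore $O((\log\log D)^4\log\log\log D)$.
\end{theorem}

\begin{proof}
Feasibility is Lemma~\ref{lem:feasible}.
Let $C$ be the total weight of the cuts.
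A node is served while flagged at most once per phase end and once per cut.
By Lemma~\ref{lem:heavy}, the cost is at most $2(\Phi(I)+C)$.
Theorem~\ref{thm:plan} and Lemma~\ref{lem:tokens} give $C=O(h^3\log h)\cdot4K\Phi(I)$, and $K=56h$.
\end{proof}

\section{Extensions}
\label{sec:ext}

We first transfer Theorem~\ref{thm:deadline} to the delay model.
We then express the ratio in terms of the number of nodes.

\subsection{General Delay Costs}

We turn a delay input $I$ into a deadline input $I'$ on the same tree, online.
The construction does not depend on which requests have been cleared.

For each request $r$ and each ancestor $x$ of $v(r)$, we maintain a time $c_x(r)$, initially $\infty$.
Let $p$ denote the parent of $x$, and put $c_p(r)=a(r)$ when $x$ is the root.
The growth of $f_r$ on $(c_p(r),c_x(r)]$ is \emph{assigned} to $x$.
Each node also has a value $g_x$, initially $\infty$.
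At time $g_x$, after any arrivals, its phase ends and $g_x$ is reset to $\infty$.

When requests arrive at time $t$, we process all nodes $x$ from the root downward, with $s_p=t$ for the root.
\begin{enumerate}
\item Set $g_x$ to the first time at which the delay assigned to $x$ since the start of its phase reaches $w_x$, or to $\infty$ if there is no such time.
This uses the new values $c_p(r)$ and the old values $c_x(r)$.
\item Set $s_x=\max\{s_p,g_x\}$.
Replace $c_x(r)$ by $\min\{c_x(r),s_x\}$ for all requests $r$ that have arrived in $T_x$.
\item If $s_x<\infty$, add to $I'$ a request at $x$ with window $[t,s_x]$.
\end{enumerate}
These updates preserve $c_p(r)\le c_x(r)$ and do not change assignments before time $t$.
The next lemma shows that $I'$ captures the cost of $I$.

\begin{lemma}
\label{lem:reduction}
We have $\Phi(I')\le2\OPT(I)$.
Every feasible schedule for $I'$ incurs delay at most $2\OPT(I)$ on $I$.
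\end{lemma}

\begin{proof}
Just before Step~1 at $x$, the only change in the delay assigned to $x$ is that new delay after time $s_p$ has been added.
So $g_x$ cannot increase, and if it decreases, then $s_x=g_x$.
Every deadline issued in $T_x$ is at least $s_x\ge g_x$.
Hence $g_x$ is always the earliest deadline issued in $T_x$ during the current phase.
The phases of the construction are thus exactly those of $I'$.

After each update,
\[
c_x(r)\le\max\{c_p(r),g_x\}
\]
for every request $r$ in $T_x$.
If $g_x$ decreased, this follows from $s_x=g_x$.
Otherwise it follows from the same inequality before the update and from $s_x=\max\{s_p,g_x\}$.
So no delay after time $g_x$ is assigned to $x$.
Consequently, a completed phase of $x$ is assigned exactly $w_x$, and the last, unfinished phase at most $w_x$.
Let $A\ge\Phi(I')$ be the total assigned delay at the end.

If the final value $c_{v(r)}(r)$ is finite, it is the deadline of a request of $I'$ issued at $v(r)$ no earlier than $a(r)$.
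A feasible schedule for $I'$ therefore clears $r$ by that time.
All delay of $r$ up to $c_{v(r)}(r)$ is assigned to its ancestors.
So the schedule incurs delay at most $A$, and it remains to prove $A\le2\OPT(I)$.

Let $e_1<e_2<\cdots$ be the phase ends of $x$, with $e_{-1}=e_0=-\infty$ and with $\infty$ as the end of the unfinished phase.
The deadline $e_{i-1}$ was issued at $x$ after time $e_{i-2}$.
So every request with $a(r)\le e_{i-2}$ has $c_x(r)\le e_{i-1}$ and contributes nothing to phase $i$.
If the optimum does not serve $x$ during $(e_{i-2},e_i]$, it therefore pays all the delay assigned to $x$ in phase $i$.
Otherwise we charge that delay, which is at most $w_x$, to such a service of $x$.
Each service of $x$ is charged at most twice, and no delay is assigned twice.
\end{proof}

Running Algorithm~\ref{alg:deadline} on $I'$ now gives the result for delays.

\begin{theorem}
\label{thm:delay}
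MLA with general delay costs has a deterministic online algorithm with competitive ratio $O((\log\log D)^4\log\log\log D)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:deadline} and Lemma~\ref{lem:reduction}, the services cost $O(h^4\log h)\OPT(I)$ and the delay is at most $2\OPT(I)$.
\end{proof}

The reduction can be combined with any deadline algorithm.

\begin{corollary}
\label{cor:blackbox}
On any tree, an $\alpha$-competitive algorithm for deadlines yields a $(4\alpha+2)$-competitive algorithm for delays.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:reduction}, it suffices to show $\OPT(I')\le2\Phi(I')$.
We use the rounding argument of~\cite{bienkowski21}.
Serve the root at its phase ends.
Going downward, serve each node $v$ at the nearest service of its parent on each side of each phase end of $v$.
Every request window in $T_v$ contains a phase end of $v$ and, by induction, a service of the parent.
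So it contains a service of $v$.
\end{proof}

\subsection{Dependence on the Number of Nodes}

Heavy paths~\cite{sleator} reduce the depth to $O(\log^2n)$ at a constant loss.
They were applied to MLA in a different way in~\cite{lin}.

\begin{corollary}
\label{cor:nodes}
On trees with $n$ nodes, both models have deterministic online algorithms with competitive ratio $O((\log\log\log n)^5)$.
\end{corollary}

\begin{proof}
Assume $n\ge2$.
A node has \emph{class} $i$ if the weight of its root path lies in $[n^i,n^{i+1})$.
Let $T^i$ be the rooted subtree of the nodes of class at most $i$.
Decompose $T^i$ into heavy paths, so that each root path meets $O(\log n)$ of them.
Let $\pi(v)$ be the weight of the prefix of its heavy path that ends at $v$.
On each heavy path, contract the nodes with $\pi(v)\le n^{i-1}$ into one node.
Contract the other nodes in groups with equal $\lfloor\log_2\pi(v)\rfloor$, adding up the weights.
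The resulting tree has depth $O(\log^2n)$.
We run our algorithm on it for the requests at nodes of class $i$, separately for each $i$.

Consider a service $S$ of the optimum that contains a node of class $i$.
Let $\omega_i$ be the weight of the nodes of $S$ in classes $i-1$ and $i$.
Then $\omega_i\ge n^i-n^{i-1}\ge n^i/2$, while all nodes of smaller classes weigh at most $n^i$ together.
Completing $S\cap T^i$ to whole groups gives weight at most
\[
2w(S\cap T^i)+n\cdot n^{i-1}\le2\omega_i+3n^i\le8\omega_i.
\]
Since $\sum_i\omega_i\le2w(S)$, the optima of the separate instances sum to at most $16\OPT(I)$.
Theorems~\ref{thm:deadline} and~\ref{thm:delay} complete the proof.
\end{proof}

\section{Conclusion}
\label{sec:concl}

We reduced the competitive ratio of MLA from linear in $D$ to polynomial in $\log\log D$, for deadlines and for general delays, without randomization.
We did not try to optimize the exponent.

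Whether a constant ratio is possible remains open.
By Corollary~\ref{cor:blackbox}, a constant ratio for deadlines would give one for delays.
In our algorithm, the depth enters only through the rounding rule.
A planner that maintains~\eqref{eq:P} with constant $R$ and constant weight per item would therefore settle the question.
It is also natural to ask for comparable bounds under submodular service costs, to which the maximum-delay guarantees of~\cite{lu} extend.

\section*{Disclosure of AI Assistance}
This manuscript, including its proofs, was produced by an AI system.
It has not been refereed or formally verified.

\end{document}
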